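# Multiplicity one and generic regularity for free boundary mean curvature flow of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the free boundary versions of Ilmanen's multiplicity one conjecture and Huisken's genericity conjecture for surfaces in a bounded mean-convex domain of $\mathbb R^3$. No curvature condition is imposed on the moving surface. Embedded discs, and generic embedded surfaces, develop only spherical and cylindrical singularities, or halves of these, for all time. Every orientable embedded free boundary surface has a free boundary Brakke flow whose singular set has parabolic dimension at most one. The main tool is a pointwise bound for the logarithm of the regularity scale by a Gaussian potential of the curvature.

## 1. Introduction

Throughout, $\Omega\subset\mathbb R^3$ is a bounded smooth domain whose boundary has nonnegative mean curvature. An *initial surface* is a compact smooth embedded surface $M\subset\overline\Omega$, possibly disconnected, with $M\cap\partial\Omega=\partial M$, that meets $\partial\Omega$ orthogonally.

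### Previous results

Edelen [E] developed the theory of free boundary Brakke flows. He proved that his flows are smooth near any point where a reflected tangent flow is a plane of multiplicity one. This says nothing about the size of the singular set unless higher multiplicity can be excluded.

Edelen, Haslhofer, Ivaki and Zhu [EHIZ] excluded it when the moving hypersurface is mean-convex, and Bao and Sarnataro [BS] treated curves. For closed surfaces, multiplicity one is a theorem of Bamler and Kleiner [BK]; another proof at the first singular time is given in [M]. Genericity of spherical and cylindrical singularities for closed surfaces follows from [BK] and work of Chodosh, Choi, Mantoulidis and Schulze [CCMS1, CCS].

Bao and Haslhofer [BH] proved that the free boundary flow in a convex domain is well-posed *provided* all singularities are cylindrical or half-cylindrical. They left open the free boundary versions of the multiplicity one and genericity conjectures. We prove both.

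### Results

A *flow* is a unit-regular, cyclic, integral free boundary Brakke flow in $\overline\Omega$, in the sense of [E, Ba], that agrees for a short time with the classical evolution of an initial surface. Tangent flows are considered for $t<0$. At boundary points they are always reflected across the limiting barrier plane.

A *shrinker* is a nonempty smooth properly embedded surface $\Sigma\subset\mathbb R^3$ with $H+x^\perp/2=0$. We identify it with the flow $\sqrt{-t}\,\Sigma$. A flow is *cylindrical* on a time interval if, at every point of its support in that interval, every tangent flow is a plane, round sphere or round cylinder of multiplicity one. Smooth flows of initial surfaces are cylindrical.

**Theorem 1 (multiplicity one).** *Let $\mathcal M^i$ be flows that are cylindrical on $[0,T_i]$ and whose initial surfaces converge smoothly to an initial surface. Suppose $0<t_0\le\liminf T_i$, $t_0<\infty$, and $\mathcal M^i\to\mathcal M$ on $[0,t_0)$. Then every nonzero tangent flow of $\mathcal M$ at a point $(x_0,t_0)$, $x_0\in\overline\Omega$, is a shrinker of multiplicity one.*

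*In particular, this holds at the first singular time of the classical flow of any initial surface.*

**Theorem 2 (discs).** *If each component of an initial surface is a disc or a sphere, then every flow starting from it is cylindrical for all time.*

**Theorem 3 (genericity).** *In any family of pairwise disjoint initial surfaces, all but countably many have the property that every flow starting from them is cylindrical for all time. Surfaces with this property are $C^\infty$-dense among orientable initial surfaces.*

**Theorem 4 (partial regularity).** *Every orientable initial surface has a flow, defined for all $t\ge0$, all of whose nonzero tangent flows are shrinkers of multiplicity one. Its singular set has parabolic Hausdorff dimension at most $1$. Hence it is smooth and properly embedded outside a closed set of times of dimension at most $1/2$.*

**Corollary 5.** *If $\Omega$ is convex, the flow of the surfaces in Theorems 2 and 3 is well-posed: the inner, outer and level set flows coincide for all time. In particular, embedded free boundary discs never fatten.*

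Theorem 1 fails in every domain that is not mean-convex. Suppose $\partial\Omega$ has negative mean curvature at $p$. Choose a closed surface in $\overline\Omega$ that touches $\partial\Omega$ only at $p$, with mean curvature vector pointing out of $\Omega$ there, and translate it slightly inward. Its flow soon touches $\partial\Omega$ tangentially, and the reflected tangent flow is a plane of multiplicity two. This is the "popping" of [E]. The dimension bound in Theorem 4 is also sharp, by the thin tori and half-tori described in [EHIZ].

### Method

Let $r(X)$ be the scale below which the flow near $X$ is a single sheet. Our main estimate (Theorem 7.1) says roughly that, for every $\delta>0$,
$$\log\frac1{r(X)}\le C_\delta+\iint\big(\delta|A|^2+C_\delta|H|^2\big)\,k_X ,$$
where $k_X$ is a backward Gaussian kernel centred at $X$. We prove it by the maximum principle, which is well suited to the boundary condition. Near a point of higher multiplicity, the left side gains $\log2$ at each dyadic scale. After a truncation of $H$, the right side gains only $O(\delta)$ on average.

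Two ideas come from [BK]: the logarithm of the distance between sheets is a supersolution, and necks cost little because embedded minimal ends separate only logarithmically. There they enter an integral argument that cuts out the necks. The pointwise estimate replaces that argument, and we do not use the main theorems of [BK].

Reflected Gaussians appear in [Bu, E], and weighted two-point functions are familiar from Neumann problems [GS]. The last step in the proof of Theorem 3 follows [CCMS2]. Lemma 5.1 is an analogue of White's topological monotonicity [W2].

## 2. Notation and quoted results

Let $N$ be the outward normal of $\partial\Omega$. Let $d$ be smooth on $\overline\Omega$, positive in $\Omega$, and equal to the distance to $\partial\Omega$ near $\partial\Omega$. Mean-convexity means $\Delta d\le0$ on $\partial\Omega$.

We write $X=(x,t)$, $Y=(y,s)$ and $|X-Y|=|x-y|+|t-s|^{1/2}$. A flow has measures $\mu_t$, and $M_t$ is the time slice of its spacetime support. The symbol $\iint$ means integration against $d\mu_s\,ds$. We write $H$, $A$, $\nu$ for the mean curvature vector, the second fundamental form and a unit normal.

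For a $2$-plane $P$ put $\mathcal L_P=\partial_t-\operatorname{tr}_PD^2$. On a smooth flow put $\square=\partial_t-\Delta$, with $\partial_t$ taken along normal trajectories. Then $\square x=0$, and $\square V=\mathcal L_{TM}V$ for ambient functions $V$.

**Free boundary flows.**

**(F1)** Flows with locally bounded mass subconverge, also after rescaling. A limit in a half-space reflects to a Brakke flow in $\mathbb R^3$. Unit-regularity and cyclicity survive both operations [E, 4.6, 4.14], [Ba, 1.2, 1.4]. Elliptic regularization gives a flow from every orientable initial surface [E, §9], [Ba, 1.2].

**(F2)** The reflected Gaussian ratios $\Theta(X,\rho)$ are almost monotone in $\rho$, which bounds area ratios. Tangent flows at $X$ are self-similar, with Gaussian area $\Theta(X)=\Theta(X,0+)$. The support is $\{\Theta\ge1\}$. For converging flows, $\limsup\Theta_i(X_i,\rho_i)\le\Theta(X)$ if $X_i\to X$ and $\rho_i\to0$. Upper bounds on the ratios pass to reflected blow-up limits [E, §§5–7].

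**(F3)** Call $X$ *regular* if $\Theta(X)=1$, and *singular* if $\Theta(X)>1$. Near a regular point the flow is smooth and properly embedded, with multiplicity one. Convergence of flows is smooth near points where the limit has density one. This holds also up to a final time [E, §8], [Ba, §3].

**(F4)** By stratification, the points at which all tangent flows are nonplanar shrinkers form a set of parabolic dimension at most $1$ [W1]. See [EHIZ, BH] for the free boundary setting.

**Ilmanen's estimates.**

**(I1)** A properly immersed surface $S$ in $B_{2\rho}$ satisfies
$$\int_{S\cap B_\rho}|A|^2\le2\int_S|H|^2+C,$$
where $C$ depends only on bounds for its genus and area ratios [I, Theorem 3].

**(I2)** Let $S_j$ be properly embedded in balls exhausting $\mathbb R^3$, with bounded area ratios and genus at most $g_0$. Suppose they converge as measures, and their supports converge locally to the support of the limit. Suppose also that $\int_{S_j\cap B_R}|H+\kappa x^\perp|^2\to0$ for all $R$, where $\kappa\ge0$ is constant. Then the limit is a smooth properly embedded solution of $H+\kappa x^\perp=0$, of genus at most $g_0$, with locally constant integer multiplicity. This is the time-slice statement proved in [I, §4]; for $\kappa=0$ see also [Su] and [BK, §2].

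**Models.**

**(S1)** Shrinkers are connected, and any two intersect [CCMS1, Appendix C]. In particular, each meets the sphere of radius $2$. Shrinkers with bounded genus and area ratios are smoothly compact, with multiplicity one [CM2].

**(S2)** A shrinker is a plane, sphere or cylinder in each of the following cases:

- $x\cdot\nu$ does not change sign [CM1];
- it splits off a line [AL];
- any two loops on it have even intersection number [Br];
- its entropy is less than $\lambda_{\rm cyl}+\delta_0$ [BW].

Here $\lambda_{\rm cyl}=\sqrt{2\pi/e}$, and $\delta_0>0$ is universal. We take $\lambda_{\rm cyl}+\delta_0<1.6$.

**(S3)** A nonzero ancient unit-regular cyclic integral Brakke flow in $\mathbb R^3$ with entropy at most $\lambda_{\rm cyl}$ is a static plane, a shrinking sphere or cylinder, a bowl soliton, or an ancient oval [CHH].

**(S4)** Let $\Sigma$ be a properly embedded minimal surface with quadratic area growth and finite total curvature. Either $\Sigma$ is a finite union of parallel planes, or it is connected and has at least two ends. The ends are graphs over a common plane, with height $O(\log|x|)$ and slope tending to zero. The area ratio at infinity equals the number of ends [HM, Sc].

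**Lemma 2.1.** *A flow that is not cylindrical for all time has an earliest point at which it fails to be cylindrical. At such a point $\Theta\ge\lambda_{\rm cyl}+\delta_0$.*

*Proof.* Suppose $1\le\Theta(X)<\lambda_{\rm cyl}+\delta_0$. The tangent cones of a slice of a tangent flow at $X$ are cyclic stationary cones of density less than $2$. Their links are geodesic nets whose only possible vertices are triple junctions, and cyclicity excludes these. By Allard's theorem the slice is a shrinker of multiplicity one, and (S2) applies. So the flow fails to be cylindrical exactly on the closed set $\{\Theta\ge\lambda_{\rm cyl}+\delta_0\}$. ∎

## 3. Integral identities

Fix $T<\infty$ and a $C^\infty$-compact set of initial surfaces. Let $\mathcal F$ be the class of flows that start in this set and are defined and cylindrical on some interval $[0,T']$ with $T'\le T$. Unless stated otherwise, constants depend only on $\Omega$ and $\mathcal F$.

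These flows satisfy $\mu_t(B_\rho)\le C\rho^2$. By (F3) they agree with the classical solutions on a uniform interval $[0,t_*]$. By (F4) almost every time is regular, that is, contains no singular point.

A *blow-up* is a limit $\mathcal N$ of flows $\mathcal M^i\in\mathcal F$, centred at $X_i$ with $\inf t_i>0$ and parabolically dilated by $1/\lambda_i$, where $\lambda_i\to0$. We require $\mathcal M^i$ to be defined at least until time $t_i-o(\lambda_i^2)$. The domains converge to $\mathbb R^3$ or to a half-space, whose boundary we call the *mirror*. The symbol $\mathcal N$ always denotes the reflected limit.

Put
$$G(z,t)=\frac{e^{-|z|^2/4t}}{4\pi t},\qquad \Phi(X,\rho)=\int G(y-x,\rho^2)\,d\mu_{t-\rho^2}(y).$$

**Lemma 3.1.** *Flows in $\mathcal F$ have the following properties.*

(a) *For every $C^2$ function $\varphi$, with no boundary condition imposed,*
$$\int\varphi\,d\mu\,\Big|_a^b=\iint(\partial_t\varphi+H\cdot D\varphi-|H|^2\varphi)=\iint(\mathcal L_{TM}\varphi-|H|^2\varphi)+\int_a^b\!\!\int_{\partial M_s}\partial_N\varphi .$$

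(b) *$\iint_{B_\rho\times[t-\rho^2,t]}|H|^2\le C\rho^2$.*

(c) *Suppose $x\in\partial\Omega$ or $d(x)\ge d_0>0$. Then for $\rho_1<\rho_2$,*
$$\Big|\Phi(X,\rho_2)-\Phi(X,\rho_1)-\iint_{\rho_1^2<t-s<\rho_2^2}\Big|H+\frac{(y-x)^\perp}{2(t-s)}\Big|^2G(y-x,t-s)\Big|\le C(d_0)\rho_2 .$$

(d) *Let $V$ be smooth on $\overline\Omega\times[a,b]$, with $\mathcal L_PV\ge0$ for all $P$ and $\partial_NV\ge0$. Then $V\ge\min_{M_a}V(\cdot,a)$ on $\operatorname{spt}\mu_b\times\{b\}$.*

*Proof.* (a) The first equality is classical if $\varphi$ vanishes near the singular set. By (F4), that set is covered by finitely many parabolic balls with $\sum\rho_j^2$ arbitrarily small. Take a standard cutoff vanishing on each ball, and let $\psi$ be their minimum. Then
$$\iint(|\partial_t\psi|+|D\psi|^2)+\sup_t\int(1-\psi)\,d\mu_t\le C\sum\rho_j^2 .$$
Brakke's inequality gives $\iint|H|^2<\infty$, so we may apply the classical identity to $\psi\varphi$ and pass to the limit. The second equality is the divergence theorem at regular times.

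(b) Take $\varphi$ in (a) to be the square of a spatial cutoff.

(c) The divergence theorem for a cutoff times $Dd$, together with (b), gives
$$\int_{t-\rho^2}^t\operatorname{length}(\partial M_s\cap B_\rho)\,ds\le C\rho^3 .$$
By (a), Huisken's computation [Hu] applies, with the extra term $\int\!\int_{\partial M_s}\partial_NG$. The assumption on $x$ gives $|(y-x)\cdot N(y)|\le C|y-x|^2$ for $y\in\partial\Omega$. Thus
$$|\partial_NG|\le C(t-s)^{-1}e^{-|y-x|^2/8(t-s)}.$$
The times $\rho^2\le t-s\le4\rho^2$ therefore contribute at most $C\rho$. Sum over dyadic $\rho$.

(d) Use (a) with $\varphi=(m-V)_+^3$, where $m$ is the minimum in question. ∎

## 4. The single-sheet scale

Choose a smooth function $f$ with $|f|\le1/10$ and
$$\partial_Nf(y)>\sup_{x\in\overline\Omega\setminus\{y\}}\frac{(x-y)\cdot N(y)}{|x-y|^2}\qquad(y\in\partial\Omega).$$
The right side is bounded above because $\partial\Omega$ is smooth and compact. Put
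$$Z(x,y)=e^{f(x)+f(y)}|x-y|.$$
Then $\frac12|x-y|\le Z\le2|x-y|$. For $x\ne y$,
$$\partial_NZ>0\quad\text{in either variable, when that variable lies on }\partial\Omega.\tag{4.1}$$
Fix $c_0\ge1$ with $|\operatorname{tr}_PD_x^2(Z^2)|\le c_0$ for all $P$. For $s\le t$ put
$$q(X,Y)=\big(Z(x,y)^2+c_0(t-s)\big)^{1/2}.$$
Let $Q(X,\rho)$ be the set of points $Y$ of the support with $s\le t$ and $q(X,Y)\le\rho$.

**Definition.** For singular $X$ put $r(X)=0$. For regular $X$, let $r(X)$ be the supremum of all $\rho\in(0,1]$ such that:

- **(R1)** every point of $Q(X,\rho)$ is regular and has $|A|<1/\rho$;
- **(R2)** $|v\cdot\nu(X)|<|v|/10$ whenever $v\ne0$ is a tangent vector at a point of $Q(X,\rho)$, or the difference of two points in one time slice of $Q(X,\rho)$;
- **(R3)** if $|\nu(X)\cdot Dd(x)|\ge1/2$, then $\rho<d(x)$.

Condition (R3) treats the barrier as a second sheet when the surface is nearly parallel to it. The conditions are open in $X$, so $r$ is lower semicontinuous. It is positive at regular points and uniformly positive for $t\le t_*$.

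**Lemma 4.1.** (a) *In a blow-up, let points $Y_i$ of the supports converge, after rescaling, to $Y$. Then*
$$\limsup r(Y_i)/\lambda_i>0\ \Longrightarrow\ \Theta_{\mathcal N}(Y)=1\ \Longrightarrow\ \liminf r(Y_i)/\lambda_i>0 .$$
*If $\mathcal N$ is a static plane of multiplicity one, then $r(Y_i)/\lambda_i\to\infty$.*

(b) *For all $X,Y$ in the support of a flow in $\mathcal F$, we have $r(Y)\le C(r(X)+|X-Y|)$.*

*Proof.* (a) Suppose $r(Y_i)>c\lambda_i$ along a subsequence. Before reflection, a slice of a tangent flow of $\mathcal N$ at $Y$ is a limit of further dilations of slices of $Q(Y_i,c\lambda_i)$. By (R1) their curvature tends to zero. So the limit consists of planes, and of half-planes orthogonal to the mirror.

By (R2) there is only one of these, and it has multiplicity one. If $y$ lies on the mirror, then $d(y_i)=o(\lambda_i)$, so (R3) and (R2) show that it is not parallel to the mirror. Hence $\Theta_{\mathcal N}(Y)=1$.

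The other assertions follow from smooth convergence (F3). Here (R3) causes no difficulty, since a smooth reflected sheet of multiplicity one meets the mirror orthogonally.

(b) Otherwise there are flows, points and scales with $r(X_i)+|X_i-Y_i|\ll\lambda_i\ll r(Y_i)$. The blow-up at $X_i$ with these scales contradicts (a). ∎

## 5. Topology and total curvature

Write $\mathsf DM$ for the abstract double of a surface $M$ along its boundary.

**Lemma 5.1.** *If $a<b$ are regular times of a flow in $\mathcal F$, then*
$$\dim H_1(\mathsf DM_b;\mathbb Z_2)\le\dim H_1(\mathsf DM_a;\mathbb Z_2).$$

*Proof.* Let $\mathcal R$ be the regular part of the flow over $[a,b]$, doubled along $\partial\Omega$. It is a $3$-manifold with boundary $\mathsf DM_a\cup\mathsf DM_b$. Normal trajectories preserve $\partial\Omega$, so they define a local flow on $\mathcal R$.

Suppose regular points $X_i$ approach the singular set. Then $r(X_i)\to0$ by Lemma 4.1(b). A blow-up at scale $r(X_i)$ has entropy at most $\lambda_{\rm cyl}$ by (F2). By Lemma 4.1(a) it is regular at the origin and is not a plane. By (S3) it is a cylinder, sphere, oval or bowl, seen before extinction.

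It follows that $|H|$ is a proper function on $\mathcal R$. It also follows that there is $K$, depending on the flow, such that each $p\in\mathcal R$ with $|H(p)|\ge K$ has one of these properties:

1. $\partial_t|H|>|H|^3/2$ at $p$ (cylinder);
2. $p$ lies on a spherical component of its slice (sphere or oval);
3. $p$ is interior to a closed disc in its slice, on whose boundary $|H|<|H(p)|/2$ (bowl).

Fix $L>2K$ with $|H|\le L$ on $M_b$. Let $\gamma$ be a mod $2$ one-cycle in a slice of $\mathcal R$, with $|H|\le L$ on $\gamma$. Discard its parts on spherical components.

The points of $\gamma$ where $|H|\ge L/2$ and property 1 fails form a compact set. Cover it by the interiors of finitely many discs as in property 3. For each disc in turn, replace the part of the cycle inside it by a chain on its boundary. This preserves the homology class and adds only points with $|H|<L/2$.

On the new cycle $|H|\le L$, and each point has $|H|<L/2$ or $\partial_t|H|>L^3/16$. Since $\{|H|\le2L\}$ is compact, we can move the cycle backward along normal trajectories, keeping $|H|\le L$, for a time independent of the cycle. After finitely many repetitions we reach time $a$.

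Thus a basis $\alpha_j$ of $H_1(\mathsf DM_b;\mathbb Z_2)$ is homologous in $\mathcal R$ to classes $\alpha_j'$ on $\mathsf DM_a$. Two of the connecting $2$-chains, in general position, meet in a compact $1$-chain. Counting its endpoints gives $\alpha_j\cdot\alpha_l=\alpha_j'\cdot\alpha_l'$. This matrix is nondegenerate, so the $\alpha_j'$ are independent. ∎

**Lemma 5.2.** (a) *Flows in $\mathcal F$ satisfy $\iint_{B_\rho\times[t-\rho^2,t]}|A|^2\le C\rho^2$.*

(b) *Suppose that, in a blow-up, $\iint|H|^2\to0$ on compact subsets of $\{t<0\}$. Then $\mathcal N$ is static for $t<0$. If nonzero, it is a minimal surface as in (S4), with integer multiplicities.*

(c) *Suppose that the centres of a blow-up satisfy $x_i\in\partial\Omega$ or $d(x_i)\ge d_0>0$. Suppose also that $\Phi_i(X_i,R\lambda_i)$ has a positive limit independent of $R>0$. Then $\mathcal N$ is an integer multiple of a shrinker of genus at most $C$.*

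*Proof.* Near $p\in\partial\Omega$, flatten the barrier by Fermi coordinates whose differential at $p$ is an isometry. The image of a regular slice meets the barrier plane orthogonally. Together with its reflection it forms an embedded $C^2$ surface $\widehat M_t$, to which (I1) and (I2) apply by $C^2$ approximation. This surface has bounded area ratios, and bounded genus by Lemma 5.1. Within distance $\rho$ of $p$, at corresponding points,
$$|\widehat H-H|\le C\rho|A|+C,\qquad |A|\le C|\widehat A|+C.\tag{5.1}$$

(a) Let $E=1+\int_{M_t\cap B_{2\rho}(p)}|H|^2$. For each ball $B_{2\sigma}(z)$ in the coordinate ball $B_\rho$, (I1) and (5.1) give
$$\int_{B_\sigma(z)}|\widehat A|^2\le C\rho^2\int_{B_{2\sigma}(z)}|\widehat A|^2+CE .$$
Let $S<\infty$ be the supremum of the left side over these balls. Covering $B_\sigma(z)$ by a bounded number of balls of radius $\sigma/4$ gives $S\le C\rho^2S+CE$. So $S\le CE$ for small $\rho$.

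Away from the barrier, use (I1) directly. Now integrate in time and use Lemma 3.1(b). Larger radii follow by covering.

(b) By Lemma 3.1(a), the limit measure is independent of $t<0$. By (a) and (5.1), after rescaling, $\widehat H-H\to0$ locally in spacetime $L^2$. So along a subsequence (I2) applies, with $\kappa=0$, at almost every negative time. The supports converge by (F2). The limit has finite total curvature by (I1), applied on arbitrarily large balls.

(c) The Gaussian area of $\mathcal N$ about the origin is constant, so $\mathcal N$ is self-similar. By Lemma 3.1(c), $H+y^\perp/(2|s|)\to0$ locally in $L^2$ on the rescaled flows. Apply (I2) as in (b), and then (S1). ∎

## 6. A Neumann supersolution kernel

**Lemma 6.1.** *There is a smooth function $k(x,y,t)$ on $\overline\Omega\times\overline\Omega\times(0,T]$ with*
$$G(x-y,t)\le k\le Ct^{-1}e^{-c|x-y|^2/t}+C,$$
*such that, in the variables $(x,t)$, we have $\mathcal L_Pk\ge0$ for all $2$-planes $P$ and $\partial_Nk=0$.*

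*Proof.* Put $G_1(z,t)=t^{-1/2}e^{-|z|^2/6t}$. Direct computation gives
$$\mathcal L_PG=\frac{|z^\perp|^2}{4t^2}G\ge0,\qquad \mathcal L_PG_1\ge\Big(\frac1{6t}+\frac{|z|^2}{18t^2}\Big)G_1 .$$
Let $\Gamma=G+aG_1$, with $a$ large.

In a thin collar, the reflected point $\tilde x=x-2d\,Dd$ has distance $d(x)$ from $\overline\Omega$. For $z=\tilde x-y$ we therefore have $d(x)\le|z|$ and $|x-y|\le3|z|$. The differential of $x\mapsto\tilde x$ is a reflection up to $O(d)$, and its second derivative is bounded. Hence, with $\tilde P$ the reflected plane,
$$\big|\mathcal L_P[\Gamma(\tilde x-y,t)]-(\mathcal L_{\tilde P}\Gamma)(z,t)\big|\le C\big(|z||D^2\Gamma|+|D\Gamma|\big)\le\frac CtG_1+Ca|z|\Big(\frac1t+\frac{|z|^2}{t^2}\Big)G_1 .$$
For $a$ large and $|z|\le z_0$ small, the right side is at most $a\mathcal L_{\tilde P}G_1$. For $|z|\ge z_0$ it is bounded.

Let $\chi\ge0$ be a cutoff supported in the collar and equal to $1$ near $\partial\Omega$. Terms containing derivatives of $\chi$ are bounded, because $|z|\ge d(x)$ is bounded below where they occur. Thus
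$$k=\Gamma(x-y,t)+\chi(x)\Gamma(\tilde x-y,t)+C_1t$$
is a supersolution for large $C_1$. The Neumann condition holds by symmetry, and the bounds follow from $|x-y|\le3|z|$. ∎

## 7. The separation estimate

**Theorem 7.1.** *For each $\delta\in(0,1)$ there are $\Lambda<\infty$ and $\theta\in(0,1)$ with the following property. Let $\mathcal M\in\mathcal F$ and $0<r_1\le\theta$. Let $g\ge0$ be a bounded Borel function on the support such that*
$$g(Y)\le\frac{\theta}{r(X)}\quad\text{whenever }0<r(X)\le r_1\text{ and }|X-Y|\le\frac{r(X)}\theta .\tag{7.1}$$
*Then at every regular point $X$,*
$$\log\frac{r_1}{r(X)}\le C+\iint_{s<t}k(x,y,t-s)\Big(\delta|A|^2+\Lambda(|H|-g)_+^2\Big).$$

The choice $g=0$ is always allowed. We first analyse the scales at which $H$ is small. Put
$$W_\eta(X,\rho)=B_{\rho/\eta}(x)\times\big(t-\rho^2/\eta^2,\ t-\eta^2\rho^2\big).$$
Call $(X,\rho)$ *quiet* if $\iint_{W_\eta(X,\rho)}|H|^2\le\eta\rho^2$.

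**Lemma 7.2.** *There is $C_0$, and for each $\delta\in(0,1)$ there is a small $\eta>0$, such that the following holds in $\mathcal F$. Suppose $r(X)\le\rho\le\eta^2$, $\rho>0$, and $(X,\rho)$ is quiet. Then $\Theta(X,\rho')>1.6$ for some $\rho'\le\rho/\eta$. If moreover $\rho=r(X)$, then one of the following holds.*

**(Neck)** *There is $R\in[\rho,\rho/\eta]$ such that every regular point $Y=(y,t-R^2)$ satisfies*
$$\log\frac{r(Y)}{r(X)}+c_0<\frac{Z(x,y)^2}{R^2}+\delta\iint_{t-R^2<s<t}|A|^2\,G(x-\cdot\,,t-s).$$

**(Sheet)** *On a backward neighbourhood of $X$ in the flow there is a smooth function $\beta\ge\log r$, with equality at $X$, such that $\square\beta(X)\ge-C_0$. If $x\in\partial\Omega$, then also $\partial_N\beta(X)>0$.*

*Proof.* Take a sequence of counterexamples with $\eta_i\to0$, and blow up at $X_i$ with scale $\rho_i$. Lengths, including $r,Z,q,d$, are measured in rescaled units until we say otherwise. By Lemma 5.2(b), the limit is a static minimal surface $\Sigma\ni0$ with multiplicities.

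If the first assertion fails along a subsequence, the area ratio at infinity is at most $1.6$. By (S4) the limit is a plane of multiplicity one. This contradicts $r(X_i)\le1$, by Lemma 4.1(a).

So assume $r(X_i)=1$. By Lemma 4.1(a), the component $\Sigma_0$ through the origin has multiplicity one. Convergence is smooth near $\Sigma_0\times(-\infty,0]$. By (F2), points of the supports with $t\le0$ accumulate only on $\Sigma\times(-\infty,0]$.

*Case 1: $\Sigma_0$ is not a plane.* Then $\Sigma=\Sigma_0$ has at least two ends. Call their common limiting normal direction vertical. We claim that whenever $Y_i\to(y,s)$ with $s<0$,
$$\limsup r(Y_i)\le C_\Sigma\log(2+|y|).\tag{7.2}$$
For $y$ in a bounded set this follows from (R1), since $\Sigma$ is not flat. For large $y$, the normal is nearly vertical, and another point of $\Sigma$ lies on the vertical line through $y$ within distance $C_\Sigma\log|y|$.

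By symmetry, a mirror is either vertical or horizontal. If it is vertical or absent, both points belong to the unreflected limit, and (R2) gives (7.2). If it is horizontal, then $y$ is within $C_\Sigma\log|y|$ of it, and (R3) gives (7.2).

Fix a large $R$ and consider points $Y=(y,-R^2)$, with $i$ large. If $|y|\le R^2$, then $r(Y)\le3C_\Sigma\log R$ by (7.2). If $|y|\ge R^2$, Lemma 4.1(b) gives
$$\log r(Y)\le\log(C|y|)\le\frac{|y|^2}{4R^2}\le\frac{Z^2}{R^2}.$$
On the other hand, a fixed nonflat compact piece of $\Sigma$ is present at all negative times. So there is $a>0$, independent of large $R$, with
$$\liminf_i\iint_{-R^2<s<0}|A|^2G\ge a\int_1^{R^2}\frac{d\tau}\tau=2a\log R .$$
Choose $R$ with $\delta a\log R>c_0+\log(3C_\Sigma\log R)$. Then (Neck) holds for large $i$, a contradiction.

*Case 2: $\Sigma_0$ is a plane.* Then $\Sigma$ is a finite union of parallel planes. In $\overline B_5\times[-5,0]$, the support splits into a smooth sheet converging to $\Sigma_0$ and a compact set $\mathcal E_i$ that accumulates only on the other planes. A mirror, if present, is orthogonal to $\Sigma_0$, or parallel to it and disjoint from it.

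For $X'=(x',t')$ on the sheet near $X_i$, with $t'\le0$, put
$$u(X')=\inf\{q(X',Y):Y\in\mathcal E_i,\ s\le t'\}.$$
If there is a parallel mirror, replace $u$ by $\min(u,d)$. We claim that for large $i$,
$$\min(r,2)=\min(u,2)\quad\text{at such points}.\tag{7.3}$$
Indeed, (R1)–(R3) hold for radii below $\min(u,2)$, by smooth convergence. With a parallel mirror, (R3) fails for radii above $d(x')$. Finally, suppose $Q(X',\sigma)$ contains a point $(y,s)\in\mathcal E_i$, where $\sigma\le2$. The point of the sheet at time $s$ nearest to $y$ is closer to $x'$ than $y$ is, by a definite amount. So it also lies in $Q(X',\sigma)$, and the chord joining the two violates (R2). This proves (7.3). In particular $u(X_i)=1$.

We now return to the original units, drop the index $i$, and construct $\beta$. There are three possibilities.

*(i) There is a parallel mirror and $u(X)=d(x)$.* Take $\beta=\log d$. Mean-convexity gives $\Delta_{\mathbb R^3}d\le Cd$. Since $D^2d(Dd,\cdot)=0$, we have $|D^2d(\nu,\nu)|\le C|\nabla d|^2$, where $\nabla$ is the gradient on the surface. As $d(x)$ is small,
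$$\square\log d=\frac{-\Delta_{\mathbb R^3}d+D^2d(\nu,\nu)}d+\frac{|\nabla d|^2}{d^2}\ge-C .$$
Here $x\notin\partial\Omega$, so (Sheet) holds. This is the only use of mean-convexity.

Otherwise $u(X)=q(X,Y)$ for some $Y=(y,s)\in\mathcal E$, and $y\ne x$.

*(ii) $s<t$.* Take $\beta=\log q(\cdot,Y)$. The choice of $c_0$ gives $\square q^2\ge0$, hence $\square\beta\ge0$. The boundary inequality is (4.1).

*(iii) $s=t$.* We first show that $Y$ is a regular interior point. By minimality, each unreflected tangent flow at $Y$ lies in $\{z\cdot p\ge0\}$, where $p=D_yZ(x,y)\ne0$.

Suppose $y\in\partial\Omega$. Then $p\cdot N>0$ by (4.1). The tangent flow is the part in $\{z\cdot N\le0\}$ of a mirror-symmetric plane, sphere or cylinder. So it is invariant under rotation by $\pi$ about the axis $\mathbb RN$. Adding the inequalities for $z$ and its rotation gives $z\cdot N\ge0$. Thus the tangent flow lies in the mirror, which contradicts multiplicity one after reflection.

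So $y$ is interior. Shrinking spheres and cylinders lie in no half-space through the origin, so $Y$ is regular.

Put $z=y-x$ and $w=z/|z|$. In the blow-up, the other planes are present at all negative times, and $Z$ converges to a constant multiple of the distance. So $y$ converges to the point of one of those planes nearest to the origin. Hence $w=\pm\nu(X)+o(1)$. Minimality also gives $\nabla_y\log Z=0$, so the component of $w$ tangent to $M_t$ at $y$ is $O(|z|)$. Thus $w=\pm\nu(Y)+o(1)$ as well.

Choose orthonormal bases $e_1,e_2$ of $T_xM_t$ and $e_1',e_2'$ of $T_yM_t$ with $e_2=e_2'$ and $e_1'-e_1=o(1)$. Identify neighbourhoods of $x$ and $y$ by the corresponding normal coordinates. Extend this identification in time along normal trajectories. We obtain a smooth map $X'\mapsto y(X')\in M_{t'}$ with $\square y=0$ at $X$. Take
$$\beta(X')=\log Z(x',y(X')).$$
By (7.3), $\beta\ge\log r$, with equality at $X$.

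The vector $v=e_1'-e_1$ is orthogonal to $e_2$ and to $e_1+e_1'$. So it is zero or nearly parallel to $w$. Since $\square z=0$ at $X$,
$$\square\log|z|=\frac{2(w\cdot v)^2-|v|^2}{|z|^2}\ge0 .$$
Also $\square(f(x)+f(y))\ge-C$, so $\square\beta(X)\ge-C$. If $x\in\partial\Omega$, then $\partial_N\beta>0$ by (4.1) and $\nabla_y\log Z=0$.

In all three cases (Sheet) holds, with $C_0$ depending only on $\Omega$ and $f$. This contradiction proves the lemma. ∎

*Proof of Theorem 7.1.* Take $\eta$ from Lemma 7.2. We may assume it is so small that $r(X)\le\eta^2$ implies $t>t_*>\eta^2$.

Let $\omega$ be the measure $(\delta|A|^2+\Lambda(|H|-g)_+^2)\,d\mu_s\,ds$, which is finite by Lemma 5.2(a). Put
$$U(X)=\int_{s<t}k(x,y,t-s)\,d\omega(Y),\qquad F=\log r+U+(C_0+1)t .$$
It suffices to show that $F\ge\log r_1$ on the regular set.

Let $\xi$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define $U_\varepsilon$ like $U$, but with the kernel $\xi((t-s)/\varepsilon)\,k$. These functions are smooth, satisfy $\mathcal L_PU_\varepsilon\ge0$ and $\partial_NU_\varepsilon=0$, and increase to $U$ as $\varepsilon\downarrow0$. So $F$ is lower semicontinuous.

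**Step 1: scales that are not quiet contribute to $U$.** We have $|H|^2\le2(|H|-g)_+^2+2g^2$ and $\iint_{W_\eta}1\le C\rho^4\eta^{-4}$. So we can fix $\theta\le\eta^2$ with the following property. If $(X,\rho)$ is not quiet and $g\le\theta/\rho$ on $W_\eta(X,\rho)$, then
$$\iint_{W_\eta(X,\rho)}(|H|-g)_+^2\ge\eta\rho^2/4 .$$
Since $k\ge G$, in this situation
$$\int_{W_\eta(X,\rho)}k(x,y,t-s)\,d\omega\ge\gamma\Lambda,\qquad\gamma=\gamma(\eta)>0.\tag{7.4}$$
We require $\gamma\Lambda\ge4\log(1/\eta)$. One more lower bound on $\Lambda$ is imposed in Step 4.

**Step 2: $F$ attains its minimum.** Singular points have density at most $\lambda_{\rm cyl}<1.6$. By (F2) there is $\rho_*\le\eta^2$, depending on the flow, such that $\Theta(X,\rho')\le1.6$ for all $X$ near the singular set and all $\rho'\le\rho_*/\eta$. We may assume $\sup g\le\theta/\rho_*$.

For such $X$, Lemma 7.2 shows that no scale $\rho_j=\eta^{2j}\rho_*$ with $\rho_j\ge r(X)$ is quiet. The sets $W_\eta(X,\rho_j)$ are disjoint, so (7.4) gives
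$$U(X)\ge2\log(\rho_*/r(X)).$$
Hence $U=\infty$ on the singular set. By Lemma 4.1(b), $F\to+\infty$ as we approach that set. So $F$ attains a finite minimum at a regular point $X$.

Suppose, for a contradiction, that $F(X)<\log r_1$. Then $\rho:=r(X)<r_1\le\eta^2$.

**Step 3: comparison with an earlier slice.** For $R\in[\rho,\rho/\eta]$, put
$$I(R)=\int_{t-R^2<s<t}k(x,y,t-s)\,d\omega .$$
Let $U_\varepsilon^-$ be the part of $U_\varepsilon$ generated by the restriction of $\omega$ to times at most $t-R^2$. Apply Lemma 3.1(d) on $[t-R^2,t]$ to
$$V(y,s)=U_\varepsilon^-(y,s)+\frac{Z(x,y)^2+c_0(s-t+R^2)}{R^2}.$$
Let $\varepsilon\downarrow0$. Since the slice is compact and the convergence is monotone, we obtain a point $Y=(y,t-R^2)$ of the support with
$$U(Y)+\frac{Z(x,y)^2}{R^2}\le U(X)-I(R)+c_0 .$$
In particular $U(Y)<\infty$, so $Y$ is regular. Now $F(Y)\ge F(X)$ gives
$$\log\frac{r(Y)}{r(X)}+c_0\ge\frac{Z(x,y)^2}{R^2}+I(R).\tag{7.5}$$

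**Step 4: $(X,\rho)$ is quiet.** Take $R=\rho/\eta$. By (7.5) and Lemma 4.1(b),
$$I(R)\le c_0+\sup_{a\ge0}\Big[\log\big(C(1+\eta^{-1}+a)\big)-\frac{\eta^2a^2}4\Big]=:C(\eta).$$
Choose $\Lambda$ with $\gamma\Lambda>C(\eta)$. By (7.1), $g\le\theta/\rho$ on $W_\eta(X,\rho)$. So (7.4) forces $(X,\rho)$ to be quiet.

**Step 5: contradiction.** Since $k\ge G$, (7.5) excludes (Neck). So (Sheet) holds. On a small compact backward neighbourhood of $X$, the function
$$X'\mapsto\beta(X')+U(X')+(C_0+1)t'+|x'-x|^4+(t-t')^2$$
has a strict minimum at $X$.

Replace $U$ by $U_\varepsilon$, and let $X_\varepsilon$ minimize the resulting smooth function. Since $U_\varepsilon\uparrow U$, we have $X_\varepsilon\to X$. For small $\varepsilon$, the point $X_\varepsilon$ cannot lie on $\partial\Omega$, because the outward derivative there is positive. So $\square$ of the smooth function is at most $0$ at $X_\varepsilon$. But it is at least $-C_0+(C_0+1)-o(1)>0$. This contradiction completes the proof. ∎

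## 8. Proof of Theorem 1

Put $X_0=(x_0,t_0)$, and assume $x_0=0$ and $\Theta(X_0)>0$. Restricted to times at most $t_0$, the $\mathcal M^i$ lie in one class $\mathcal F$. Constants may now depend on the sequence and on $X_0$.

**Step 1: all tangent flows have the same multiplicity.** Lemma 3.1(c) implies that the Gaussian areas $\Phi(X_0,\rho)$ of $\mathcal M$ converge as $\rho\to0$. By a diagonal argument, every tangent flow at $X_0$ is a blow-up of the $\mathcal M^i$ to which Lemma 5.2(c) applies. So it has the form $m\Sigma$, where $\Sigma$ is a shrinker with bounded genus and area ratios.

The set of tangent flows is compact. It is also connected, because rescalings of $\mathcal M$ at comparable small scales are close, by self-similarity of their limits. By (S1), $m$ is continuous on this set, hence constant. Suppose $m\ge2$.

**Step 2: the scale $r$ collapses.** Put $\ell(X)=|X-X_0|$. We claim that for each $\varepsilon>0$ there is $\ell_0>0$ such that, for every $\tau>0$ and all $i\ge i(\tau)$,
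$$r(X)\le\varepsilon\,\ell(X)\quad\text{on }\mathcal M^i\cap\{\ell\le\ell_0,\ t\le t_0-\tau\}.\tag{8.1}$$
If not, for each $j$ there are violating points, for infinitely many $i$, whose values of $\ell$ converge to some $\lambda_j\in(0,1/j]$. Choose $i=i_j$ sufficiently large and blow up about $X_0$ at scale $\lambda_j$. The limit is a tangent flow $m\Sigma$ of $\mathcal M$. By Lemma 4.1(a) it has a point of density one, at a time $\le0$. But every nonzero density of $m\Sigma$ is at least $m$. This proves (8.1).

**Step 3: applying the estimate.** Let $\delta\in(0,1)$, and take $\Lambda,\theta$ from Theorem 7.1. Let $L\ge1$, and put
$$K=L(L+2),\qquad g=K/\ell,\qquad\varepsilon=\theta/(2K),\qquad r_1=\min(\theta,\varepsilon\ell_0).$$
Put $\rho_j=2^{-j}$. Fix a large $J$, and restrict $\mathcal M^i$ to times $t\le t_0-\rho_J^2$, with $i$ large depending on $J$.

If $0<r(X)\le r_1$, then $r(X)\le\varepsilon\ell(X)$ by (8.1) and the choice of $r_1$. If also $|X-Y|\le r(X)/\theta$, then $\ell(Y)\ge\ell(X)/2$, and so $g(Y)\le\theta/r(X)$. Thus (7.1) holds.

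By (S1) and compactness of the set of tangent flows, the slice at time $t_0-\rho_J^2$ has area at least $c\rho_J^2$ in $B_{3\rho_J}$. Almost every point of this set is regular, and $r\le2\rho_J$ on it by (8.1). We average Theorem 7.1 over this set.

For $\sigma=t_0-s>\rho_J^2$, we have
$$\rho_J^{-2}\int_{B_{3\rho_J}}k(x,y,\sigma-\rho_J^2)\,d\mu^i_{t_0-\rho_J^2}(x)\le C\sigma^{-1}e^{-c|y|^2/\sigma}+C .$$
For $\sigma\ge2\rho_J^2$ this is the pointwise bound on $k$. For $\sigma\le2\rho_J^2$, split the Gaussian into two equal factors, bound one pointwise, and integrate the other using the area bounds. Therefore
$$J\log2\le C'+C\iint_{\sigma>\rho_J^2}\sigma^{-1}e^{-c|y|^2/\sigma}\Big(\delta|A|^2+\Lambda(|H|-g)_+^2\Big).\tag{8.2}$$
Here and below, $C$ and $c$ are independent of $\delta,L,J$. The constant $C'$ may depend on $\delta$ and $L$, but not on $J$.

**Step 4: summing over scales.** Split the integral into the time shells $\rho_j^2<\sigma\le4\rho_j^2$, $j\le J$. The finitely many shells with $4\rho_j^2>t_0$ are absorbed in $C'$.

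Cover space by balls of radius $\rho_j$. By Lemma 5.2(a), the $|A|^2$ term contributes at most $C\delta$ on each shell. By Lemma 3.1(b), the part of the $H$ term with $|y|\ge L\rho_j$ contributes at most $C\Lambda e^{-cL^2}$.

Where $|y|\le L\rho_j$, we have $g\ge L/\rho_j\ge|y|/(2\sigma)$, so
$$(|H|-g)_+\le\Big|H+\frac{y^\perp}{2\sigma}\Big| .$$
There the weight in (8.2) is at most $C(L)G(y,\sigma)$. By Lemma 3.1(c), these regions contribute at most $C'$ *in total*. Hence
$$J\log2\le C'+C\big(\delta+\Lambda e^{-cL^2}\big)J .$$
Choose $\delta$, and then $L$, so that the coefficient of $J$ on the right is less than $\log2$. Letting $J\to\infty$ gives a contradiction. So $m=1$.

For a single flow that is cylindrical on $[0,t_0)$, apply this to its restrictions to $[0,t_0-1/i]$. This covers the first singular time. ∎

## 9. Proofs of the remaining results

*Proof of Theorem 2.* Suppose the flow is not cylindrical, and let $X$ be an earliest point as in Lemma 2.1. By Theorem 1, a tangent flow at $X$ is a shrinker $\Sigma$ of multiplicity one, so the convergence to it is smooth.

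The doubled initial surface is a union of spheres. By Lemma 5.1, so is every doubled regular slice before $X$. Hence any two loops in $\Sigma$ have even intersection number. By (S2), $\Sigma$ is a plane, sphere or cylinder, contrary to Lemma 2.1. ∎

**Lemma 9.1.** *Two flows that have disjoint initial surfaces and are cylindrical on $[0,t_0)$ have disjoint supports on $[0,t_0]$.*

*Proof.* Their sum is a cylindrical flow before the first contact. By Theorem 1, a tangent flow of the sum at a first contact point is a connected shrinker of multiplicity one. It is also the sum of two nonzero integral self-similar flows. This contradicts the constancy theorem. ∎

*Proof of Theorem 3.* Suppose uncountably many surfaces $M^\alpha$ in the family have a flow $\mathcal M^\alpha$ that is not cylindrical. Let $X_\alpha$ be an earliest point as in Lemma 2.1. Pass to an uncountable subfamily in which the times $t_\alpha$ lie in a compact subset of $(0,\infty)$, and either all $x_\alpha$ lie on $\partial\Omega$ or all satisfy $d(x_\alpha)\ge d_0>0$.

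Write $\Phi_\alpha(\rho)$ for the Gaussian area of $\mathcal M^\alpha$ at $X_\alpha$. For a fixed large $n_0$, the data
$$\big(M^\alpha,\ X_\alpha,\ \Phi_\alpha(0+),\ (\Phi_\alpha(1/n))_{n\ge n_0}\big)$$
lie in a second countable space. So there are distinct members, indexed by $i=0,1,2,\dots$, whose data converge to those of member $0$. By Lemma 9.1, $\lambda_i=|X_i-X_0|$ is positive, and it tends to zero.

For $\rho\le1/n$, Lemma 3.1(c) gives
$$\Phi_i(0+)-C\rho\le\Phi_i(\rho)\le\Phi_i(1/n)+C/n .$$
Hence $\Phi_i(R\lambda_i)\to\Phi_0(0+)$ for every $R>0$.

Rescale about $X_0$ by $1/\lambda_i$ and pass to a subsequence. The points $X_i$ converge to some $(x',t')\ne(0,0)$. By Theorem 1, $\mathcal M^0$ converges smoothly to $\Sigma_t=\sqrt{-t}\,\Sigma$, where $\Sigma$ is not a plane, sphere or cylinder. By Lemma 5.2(c), the $\mathcal M^i$ converge to a multiple of
$$\Sigma_t'=x'+\sqrt{t'-t}\,\Sigma'$$
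for some shrinker $\Sigma'$.

We claim that, for almost every $t<\min(0,t')$, the surface $\Sigma_t'$ lies weakly on one side of $\Sigma_t$. By Lemma 5.2(a) and Fatou's lemma, along a subsequence the doubled slices of $\mathcal M^i$ have locally bounded $\int|\widehat H|^2$. By Lemma 9.1 they avoid the doubled slices of $\mathcal M^0$. So, in balls exhausting $\mathbb R^3$, they split into two parts without boundary, one on each side.

Each part subconverges to an integral varifold with locally $L^2$ mean curvature, supported on the connected smooth surface $\Sigma_t'$. Its multiplicity is integer valued and locally $W^{1,1}$, hence constant. One of the two limits is nonzero, which proves the claim.

Take such times $t_j\to-\infty$ for which the side is the same, and put $\varepsilon_j=(-t_j)^{-1/2}$. Then
$$\varepsilon_jx'+(1+\varepsilon_j^2t')^{1/2}\,\Sigma'$$
lies weakly on a fixed side of $\Sigma$. In the limit so does $\Sigma'$. By (S1) and the strong maximum principle, $\Sigma'=\Sigma$. We now look at the leading term of the normal displacement.

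If $x'=0$, then $t'\ne0$ and the leading term is $\frac12\varepsilon_j^2t'\,x\cdot\nu$. So $x\cdot\nu$ does not change sign.

If $x'\ne0$, then $h=x'\cdot\nu$ does not change sign, say $h\ge0$. On a shrinker,
$$\Delta h-\tfrac12x\cdot\nabla h=-|A|^2h .$$
Integrate this against $e^{-|x|^2/4}$, using cutoffs and the boundedness of $h$. We get $|A|^2h\equiv0$. By the strong maximum principle, $h>0$ or $h\equiv0$. So $\Sigma$ is flat or splits off a line.

In every case (S2) shows that $\Sigma$ is a plane, sphere or cylinder, a contradiction. This proves countability.

For density, let $M$ be an orientable initial surface. Choose a vector field that is transverse to $M$, tangent to $\partial\Omega$, and independent of the normal variable in Fermi coordinates near $\partial\Omega$. For small times its flow carries $M$ through pairwise disjoint initial surfaces. Apply the first assertion to this family. ∎

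*Proof of Theorem 4.* By Theorem 3 and (F1), there are flows, cylindrical for all time, whose initial surfaces converge smoothly to the given one. A subsequence converges to a flow starting from that surface. Theorem 1 applies at every positive time. By unit-regularity, all tangent flows at singular points are nonplanar shrinkers. The dimension bound follows from (F4), and projection to the time axis halves parabolic dimension. ∎

*Proof of Corollary 5.* In a convex domain, the inner and outer flows are the supports of flows in our sense [Ba, Theorem 1.8]. By Theorem 2 or 3, all their singularities are spherical or cylindrical, or halves of these, with multiplicity one. The conclusion is then [BH, Theorems 1.2 and 1.4, Corollary 1.5]. ∎
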